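\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[subsection]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Hof}{\mathrm{Hof}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{Hofer's metric and the Sobolev diameter of groups of
Hamiltonian diffeomorphisms}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $L^1$-metric on the Hamiltonian group of a closed surface
dominates Hofer's metric, with optimal H\"older exponent $2/3$ at small
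distances. Domination persists for the weaker metrics given by the
$W^{s,p}$-norm of the Hamiltonian, with $s<1$ and $sp>1$. As a result, the group
of area-preserving diffeomorphisms of $S^2$ has infinite $W^{s,p}$-diameter if
$s=1$ or $sp>1$, and diameter zero for all other $0<s\le 1\le p<\infty$. The
case $s=1$ is the theorem of Brandenbursky and Shelukhin. In dimension $2n$ the
distance is non-degenerate exactly when $s=1$ or $sp>n$, and $\Ham(\C P^n)$ has
infinite diameter when $sp>n$, in particular in the $L^p$-metric for $p>n$. The
proofs use traces of Hamiltonians on randomly placed grids and Lagrangian
submanifolds, together with Sikorav's trick applied at every dyadic scale.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

A norm on Hamiltonian functions assigns a length to each Hamiltonian isotopy,
and hence a right-invariant distance to the group $\Ham(M)$. The $L^2$-norm of
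the gradient gives the metric of ideal hydrodynamics. On a surface, the
$H^{1/2}$-norm gives the metric whose geodesics solve the surface
quasi-geostrophic equation (see \cite{BHP}). The uniform norm gives Hofer's
metric. Two basic questions about such a distance are whether it separates
points and whether it is unbounded.

Shnirel'man \cite{Sh} conjectured that the hydrodynamic metric is unbounded in
dimension two. After the work of Eliashberg and Ratiu \cite{ER}, the sphere was
the difficult case. It was settled by Brandenbursky and Shelukhin \cite{BS17},
who showed that $\Ham(S^2)$ has infinite $L^p$-diameter for all $p\ge1$. A
shorter proof was found by Marcinkowski \cite{Ma}, and the method was developed
further in \cite{BMS,BS25,Br}. These works bound the average complexity of the
braids traced by the flow in terms of the average length of a trajectory. They
therefore need the velocity field to be at least in $L^1$.

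Much less was known for weaker norms. Bauer, Harms and Preston \cite{BHP} proved
that the distance defined by the $H^\sigma$-norm of the velocity vanishes on
Hamiltonian groups for $\sigma\le-1/2$. They conjectured that this is sharp, and
left the range $-1/2<\sigma<0$ open even on surfaces. For the full
diffeomorphism group the corresponding vanishing results are due to Jerrard and
Maor \cite{JM}. On closed simply connected symplectic manifolds of dimension
$2n\ge4$, the only route to infinite $L^p$-diameter that we know of in the
literature is the Sobolev embedding $W^{1,p}\subset C^0$. It reduces the problem
to Hofer's geometry when $p>2n$.

The main result of this paper is that the comparison with Hofer's metric
survives below the range of the Sobolev embedding. On surfaces it holds for all
$L^p$-metrics, and in fact for each Sobolev metric in our scale that is not
identically zero. This extends the theorem of \cite{BS17} to the largest
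possible range of exponents. We also locate the vanishing threshold on all
closed symplectic manifolds. It is the conjectured one on surfaces, and a
different one in higher dimensions. Finally, we lower the bound $p>2n$ for
infinite diameter to $p>n$ on $\C P^n$, and to $p>2n-1$ on every manifold of
infinite Hofer diameter.

\textbf{Comparison with \cite{BS17}}

No braids appear in our arguments. The starting observation is that an unbounded
Sobolev function may still be bounded on almost every submanifold of a given
dimension. Once a Hamiltonian is controlled on a fixed grid, we can make it
vanish near the grid at a controlled cost in Hofer's metric. The flow then
preserves the cells of the grid. Its energy can be shared equally among the
cells, which replaces a maximum by an average, and the procedure is repeated
inside each cell. The word length estimate of \cite{BS17} and its application to
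right-angled Artin groups are not recovered by this method.

\subsection{Preliminaries}

\subsubsection{The $W^{s,p}$-metric}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension
$2n$, with the measure $\mu=\omega^n$ and a Riemannian metric, and
\[0<s\le1,\qquad 1\le p<\infty.\]
For $F\in C^\infty(M)$ put $[F]_{1,p}=\|dF\|_{L^p}$, and for $s<1$ put
\[[F]_{s,p}=\left(\int_M\int_M
\frac{|F(x)-F(y)|^p}{\dist(x,y)^{2n+sp}}\,d\mu(x)\,d\mu(y)\right)^{1/p}.\]
A Hamiltonian is a smooth function $H$ on $[0,1]\times M$. Its flow is
$\phi_H^t$, and $\phi_H=\phi^1_H$. It is \emph{normalized} if each $H_t$ has mean
zero. Define
\[l_{s,p}(H)=\int_0^1[H_t]_{s,p}\,dt,\qquad
\|\phi\|_{s,p}=\inf_{\phi_H=\phi}l_{s,p}(H),\qquad
d_{s,p}(\phi,\psi)=\|\psi\phi^{-1}\|_{s,p}.\]
Concatenation and time reversal show that $d_{s,p}$ is a right-invariant
pseudo-metric. Up to bi-Lipschitz equivalence, $d_{1,p}$ is the $L^p$-metric and
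$d_{s,2}$ is given by the $H^{s-1}$-norm of the velocity. Multiplying $\omega$
by a positive constant changes all norms by constant factors. Recall also that
$\Ham(S^2)$ is the group of all area- and orientation-preserving diffeomorphisms
of $S^2$.

We use three standard facts. First, $d_{s',p}\le Cd_{s,p}$ for $s'<s$. Second,
$\|F\|_{L^p}\le C[F]_{s,p}$ if $F$ has mean zero. Third, each $g\in\Ham(M)$ is
bi-Lipschitz, so
\begin{equation}\label{conj}
\|g\phi g^{-1}\|_{s,p}\le C_g\|\phi\|_{s,p}\qquad\text{for all }\phi.
\end{equation}

{\bf Terminology:} The letters $c,C$ denote positive constants. They may depend
on $M,s,p$ and on auxiliary choices made once and for all, but not on the
Hamiltonian or on the scale.

\subsubsection{Hofer's metric}

Write $\osc_YF=\max_YF-\min_YF$. Hofer's norm is
$\|\phi\|_\Hof=\inf_{\phi_H=\phi}\int_0^1\osc_MH_t\,dt$. It is
conjugation-invariant and defines the bi-invariant metric $d_\Hof$. The path
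$(\phi_K^t)^{-1}\phi_H^t$ is generated by $(H_t-K_t)\circ\phi_K^t$, whence
\begin{equation}\label{hof}
d_\Hof(\phi_H,\phi_K)\le\int_0^1\osc_M(H_t-K_t)\,dt.
\end{equation}
We say that $\phi$ \emph{displaces} $Y$ if $\phi(Y)\cap Y=\emptyset$. In this
case $\|\phi\|_\Hof\ge cr^2$ when $Y$ is a symplectic ball of radius $r$
\cite{LM1}. When $Y$ is a closed Lagrangian submanifold,
$\|\phi\|_\Hof\ge e(Y)$ for a constant $e(Y)>0$, by Chekanov's theorem
\cite{Ch}.

\subsubsection{Random deformations}

Choose functions $f_1,\dots,f_N$ whose differentials span every cotangent space
of $M$. For $v\in\R^N$ let $g_v$ be the time-one map of $\sum v_if_i$. For each
$x\in M$ the map $v\mapsto g_v(x)$ is a submersion at $v=0$. By compactness, if
$V$ is any sufficiently small closed ball about $0$, all these maps are
submersions near $V$, and they push Lebesgue measure on $V$ forward to measures
of uniformly bounded density. Fix such a $V$ and denote by $\E$ the average over
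$v\in V$. Then
\begin{equation}\label{density}
\E\,G(g_vx)\le C\int_MG\,d\mu\qquad
\text{for all $x\in M$ and all measurable $G\ge0$}.
\end{equation}
The maps $g_v$, $v\in V$, are uniformly bi-Lipschitz. The Hamiltonian
$H\circ g_v$ generates $g_v^{-1}\phi_Hg_v$, and it is normalized if $H$ is.

\subsubsection{Cubes and cells}

After rescaling $\omega$, there are symplectic embeddings
$\kappa_1,\dots,\kappa_m:[-1,2]^{2n}\to M$ such that the sets
$B_b=\kappa_b([0,1]^{2n})$ cover $M$. Put $\Gamma=\bigcup_b\partial B_b$. A
\emph{cube of level $j$} is the image under some $\kappa_b$ of a closed dyadic
subcube of $[0,1]^{2n}$ of side $2^{-j}$. The index $b$ is part of the data. The
set $\cQ_j$ of such cubes has $m2^{2nj}$ elements, and each has $2^{2n}$
\emph{children} in $\cQ_{j+1}$. Fix $j_0\ge2$ so large that no cube of level
$j_0$ contains any $\partial B_b$. Only levels $j\ge j_0$ will be used.

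The \emph{cell} of a cube $Q$ with index $b$ is the open, possibly empty, set
\[U_Q=\operatorname{int}Q\setminus\bigcup_{a<b}B_a.\]
Cells of the same level are disjoint, and the cell of a child of $Q$ lies in
$U_Q$. Let $\Gamma_j$ be the complement of the union of the cells of level $j$.
Then $\Gamma_j\subset\Gamma_{j+1}$ and
$\Gamma_j\subset\bigcup_{Q\in\cQ_j}\partial Q$. Finally, choose a vertex $x_Q$
of each cube, and put
\[Y_Q=(\Gamma\cap Q)\cup\bigcup_{Q'\text{ a child of }Q}\partial Q'.\]
This set contains $x_Q$ and $\partial U_Q$, as well as $x_{Q'}$ and
$\partial U_{Q'}$ for each child $Q'$ of $Q$.

\subsection{Main results}

The central estimate is the following.

\begin{thm}\label{T1}
Suppose that $2n-1<sp<2n$, or that $n=s=p=1$. Put $\beta=2n/p-s$ and
$\alpha=2/(2+\beta)$. Then for all $\phi\in\Ham(M)$,
\[\|\phi\|_\Hof\le C\left(\|\phi\|_{s,p}^{\alpha}+\|\phi\|_{s,p}\right).\]
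The exponent $\alpha$ cannot be increased.
\end{thm}

For the $L^1$-metric on a surface $\alpha=2/3$. If $sp\ge2n$, we may apply the
theorem with a smaller value of $s$. Thus
\begin{equation}\label{coarse}
d_\Hof\le C(1+d_{s,p})\qquad\text{whenever $sp>2n-1$ or $n=s=p=1$.}
\end{equation}
On a surface this condition says that $s=1$ or $sp>1$. The next theorem shows
that it cannot be relaxed there.

\begin{thm}\label{T2}
If $s=1$ or $sp>n$, then $d_{s,p}$ is a metric on $\Ham(M)$. If $s<1$ and
$sp\le n$, then $d_{s,p}$ vanishes identically.
\end{thm}

Take $p=2$ and $-1<\sigma<0$. On surfaces the $H^\sigma$-distance on $\Ham(M)$
is then non-degenerate exactly when $\sigma>-1/2$, as conjectured in \cite{BHP}.
In dimension at least four it vanishes for all these $\sigma$. The case $s=1$ of
Theorem \ref{T2} is elementary and well known, and the case $p=2$, $s\le1/2$ is
the theorem of \cite{BHP}.

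The Hofer diameter is infinite for the sphere \cite{Po} and for closed surfaces
of positive genus \cite{LM2}. So \eqref{coarse} and Theorem \ref{T2} give a
dichotomy.

\begin{cor}\label{C1}
Let $\Sigma$ be a closed symplectic surface, for instance $S^2$. The
$d_{s,p}$-diameter of $\Ham(\Sigma)$ is infinite if $s=1$ or $sp>1$, and is zero
otherwise.
\end{cor}

More generally, \eqref{coarse} transfers large-scale lower bounds from Hofer's
metric to $d_{s,p}$. For $s=1$ the following statements were obtained by means
of braids in \cite{BS17,BS25}.

\begin{cor}\label{C2}
Let $s=1$ or $sp>1$, and equip $\Ham(S^2)$ with $d_{s,p}$.
\begin{enumerate}
\item For each $k$ there is a bi-Lipschitz group monomorphism
$\R^k\to\Ham(S^2)$.
\item The space of equators has infinite diameter in the quotient distance, and
the distance to the set of autonomous diffeomorphisms is unbounded.
\end{enumerate}
\end{cor}

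In higher dimensions \eqref{coarse} has the following consequence. A list of
manifolds to which it applies can be found in the introduction to \cite{JK}.

\begin{cor}\label{C3}
If $\Ham(M)$ has infinite Hofer diameter, then it has infinite $L^p$-diameter
for all $p>2n-1$.
\end{cor}

For projective spaces we reach the threshold of Theorem \ref{T2}.

\begin{thm}\label{T3}
Let $M$ be $\C P^n$ with the Fubini--Study form, or $S^2\times S^2$ with factors
of equal area. Suppose that $sp>n$, or that $n=s=p=1$. Then the
Entov--Polterovich quasimorphism $\nu$ satisfies
\[|\nu(\phi)|\le C\|\phi\|_{s,p},\]
and $\Ham(M)$ has infinite $d_{s,p}$-diameter. In particular, the
$L^p$-diameter of $\Ham(\C P^n)$ is infinite for all $p>n$.
\end{thm}

\begin{rmk}
The estimate of Theorem \ref{T3} fails for all other $(s,p)$; see the end of
Section \ref{S3}. We do not decide whether the $L^p$-diameter of $\Ham(\C P^n)$
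is infinite when $n\ge2$ and $p\le n$, nor whether \eqref{coarse} holds for
$n<sp\le2n-1$.
\end{rmk}

\subsection{Outline of the proof}

Theorem \ref{T1} rests on an analytic lemma and a symplectic proposition. The
lemma bounds the oscillation of a function on a randomly placed set of small
dimension. Its proof combines a pointwise inequality of Haj{\l}asz type
\cite{Ha} with Kolmogorov's chaining argument. Averaging over the position of a
grid is a device familiar from the Federer--Fleming deformation theorem.

\begin{lma}\label{trace}
Let $A,\rho>0$, and let $Y\subset M$ be a compact set of diameter at most
$A\rho$. Assume one of the following.
\begin{enumerate}
\item[(i)] For some $0\le k<sp$ and every integer $i\ge0$, the set $Y$ has a
$2^{-i}\rho$-dense subset with at most $A2^{ik}$ points.
\item[(ii)] We have $n=s=p=1$, the length of $Y$ is at most $A\rho$, and any two
points of $Y$ are joined by a rectifiable arc in $Y$.
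\end{enumerate}
Then for all $F\in C^\infty(M)$,
\[\Big(\E\big(\osc_Y(F\circ g_v)\big)^p\Big)^{1/p}\le C\rho^s[F]_{s,p},\]
where $C$ depends on $A$ and $k$, but not on $Y$ or $\rho$.
\end{lma}

The proposition says that a flow preserving all cells of one level costs,
in Hofer's metric, essentially the average of its costs on the individual cells.
It is a form of Sikorav's trick \cite[Section 5.6]{HZ}. The commutator identity
in the proof is of the kind used in \cite{BIP}, and the idea of sharing energy
among disjoint copies of a set is also known (cf.\ \cite{PS23}). What matters
here is that the error is summable over the levels.

\begin{prop}\label{spread}
For each $Q\in\cQ_j$ let $G^Q$ be a Hamiltonian with compact support in $U_Q$.
Then the time-one map $\psi$ of $\sum_QG^Q$ satisfies
\[\|\psi\|_\Hof\le C4^{-j}+C2^{-2nj}\sum_{Q\in\cQ_j}\int_0^1\max|G^Q_t|\,dt.\]
\end{prop}

To prove Theorem \ref{T1}, we split a Hamiltonian into a coarse part and one
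part for each level $j$. The latter is supported in the cells of level $j$, and
on $U_Q$ it is bounded by the oscillation of the Hamiltonian on $Y_Q$, up to a
small error. Theorem \ref{T3} and the non-degeneracy in Theorem \ref{T2} follow
from Lemma \ref{trace} applied to a Lagrangian torus. The vanishing in Theorem
\ref{T2} is proved in Appendix \ref{A}.

\section{Proofs}

\begin{proof}[Proof of Lemma \ref{trace}]
Write $F_v=F\circ g_v$. We first show that for all $x,y\in M$,
\begin{equation}\label{two}
\big(\E|F_v(x)-F_v(y)|^p\big)^{1/p}\le C\dist(x,y)^s[F]_{s,p}.
\end{equation}
If $s=1$, then $|F_v(x)-F_v(y)|$ is at most $C$ times the integral of
$|dF|\circ g_v$ along a minimizing geodesic from $x$ to $y$. Minkowski's
inequality and \eqref{density} give \eqref{two}.

If $s<1$, put
\[D(x)=\left(\int_M\frac{|F(x)-F(z)|^p}{\dist(x,z)^{2n+sp}}\,d\mu(z)
\right)^{1/p},\]
so that $\|D\|_{L^p}=[F]_{s,p}$. Let $r=\dist(x,y)>0$. The ball of radius $r$
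about $x$ has measure at least $cr^{2n}$, and its points are within $2r$ of both
$x$ and $y$. Averaging $|F(x)-F(y)|\le|F(x)-F(z)|+|F(z)-F(y)|$ over $z$ in this
ball and applying H\"older's inequality, we get
\[|F(x)-F(y)|\le C\dist(x,y)^s\big(D(x)+D(y)\big).\]
Now \eqref{two} follows from this inequality at the points $g_vx,g_vy$, and from
\eqref{density} with $G=D^p$.

Assume (i), and let $Y_i$ be the given subsets. For $y\in Y_{i+1}$ choose
$\pi_i(y)\in Y_i$ within distance $2^{-i}\rho$ of $y$. Since $\bigcup_iY_i$ is
dense in $Y$,
\[\osc_YF_v\le\max_{y,y'\in Y_0}|F_v(y)-F_v(y')|
+2\sum_{i\ge0}\max_{y\in Y_{i+1}}|F_v(y)-F_v(\pi_iy)|.\]
The $p$-th power of a maximum is at most the sum of the $p$-th powers. Hence by
\eqref{two} the $L^p(V)$-norm of the right-hand side is at most
\[C\sum_{i\ge0}2^{ik/p}(2^{-i}\rho)^s[F]_{s,p}.\]
The series converges because $sp>k$.

In case (ii) we have $\osc_YF_v\le C\int_Y|dF|\circ g_v$, the integral being
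taken with respect to length. It remains to apply \eqref{density}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spread}]
Put $\delta=2^{-j}$. Sort the cubes of level $j$ by their index $b$ and by the
residues modulo $3$ of their $2n$ integer coordinates. There are $m3^{2n}$
classes, and $\psi$ is the product of the maps corresponding to the classes. So
we may assume that $G^Q=0$ outside one class, and work in the corresponding
chart.

This class is a rectangular array of $k\ge c2^{2nj}$ cubes, with spacing
$3\delta$. Going back and forth along the rows, enumerate it as $D_1,\dots,D_k$
so that $D_{i+1}=D_i+3\delta e_i$, where $\pm e_i$ is a standard basis vector.
Consider the sets
\[D_i+[0,\tfrac32\delta]\,e_i,\qquad 1\le i<k.\]
Their mutual distances are at least $\delta/2$, since the enumeration passes
through each cube once and never traverses an edge of the array in both
directions. The translation by $\frac32\delta e_i$ is generated by an affine
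Hamiltonian which is $O(\delta^2)$ on the $\delta/5$-neighborhood of the $i$-th
set. Cutting off these Hamiltonians in these disjoint neighborhoods and adding
them, we obtain a map of Hofer norm $O(\delta^2)$ that moves each $D_i$, $i<k$,
halfway to $D_{i+1}$. The second halves of the translations are treated in the
same way. Thus there is $h\in\Ham(M)$ with
\[\|h\|_\Hof\le C4^{-j}\]
whose restriction to $D_i$ is the translation onto $D_{i+1}$, for all $i<k$.

Let $\mathcal G$ be the group of time-one maps of Hamiltonians with compact
support in $\operatorname{int}D_1$. For $f_1,\dots,f_k\in\mathcal G$ denote by
$(f_1,\dots,f_k)\in\Ham(M)$ the map that acts on $D_i$ as the translate of
$f_i$, and is the identity elsewhere. Put $u_i=f_k\cdots f_{i+1}$ and
$u=(u_1,\dots,u_{k-1},1)$. Then $huh^{-1}=(1,u_1,\dots,u_{k-1})$, and therefore
\[(f_1,\dots,f_k)=u^{-1}huh^{-1}\cdot(f_k\cdots f_1,1,\dots,1).\]
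The commutator has Hofer norm at most $2\|h\|_\Hof$. Consequently, two tuples
with the same product $f_k\cdots f_1$ are at Hofer distance at most
$4\|h\|_\Hof$.

Now write $\psi=(f_1,\dots,f_k)$, put $\ell=\sum_Q\int_0^1\max|G^Q_t|\,dt$, and
let $\eps>0$. By concatenation, $f_k\cdots f_1$ is generated by a Hamiltonian
$G$ supported in $\operatorname{int}D_1$ with $\int_0^1\max|G_t|\,dt=\ell$.
After a change of time we may assume that $\max|G_t|\le\ell+\eps$ for all $t$.
Dividing $[0,1]$ into $k$ equal intervals gives
$f_k\cdots f_1=f'_k\cdots f'_1$, where each $f'_i$ is generated in time one by a
Hamiltonian supported in $\operatorname{int}D_1$ and bounded by $(\ell+\eps)/k$.
As the $D_i$ are disjoint, $\|(f'_1,\dots,f'_k)\|_\Hof\le2(\ell+\eps)/k$. Hence
$\|\psi\|_\Hof\le4\|h\|_\Hof+2\ell/k$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $H$ be a normalized Hamiltonian with $\phi_H=\phi$, and put $l=l_{s,p}(H)$.
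We may assume that $l>0$. We shall prove that for every integer $k\ge j_0$,
\begin{equation}\label{scale}
\|\phi\|_\Hof\le C\big(4^{-k}+2^{k\beta}\,l\big).
\end{equation}

\emph{Step 1: decomposition of the Hamiltonian.}
Fix $v\in V$ and put $K=H\circ g_v$. For a cube $Q$ let
\[I_Q(t)=\big[\min_{Y_Q}K_t,\ \max_{Y_Q}K_t\big],\qquad w_Q(t)=\osc_{Y_Q}K_t.\]
Let $\Lambda>0$ be a common Lipschitz constant of the functions $K_t$. For each
$j$ choose a smooth function $\chi_j:M\to[0,1]$ equal to $1$ near $\Gamma_j$ and
supported in the $4^{-j}/\Lambda$-neighborhood of $\Gamma_j$. Define a
Hamiltonian $P^j$ by $P^j=K$ on $\Gamma_j$ and
\[P^j_t=\chi_jK_t+(1-\chi_j)K_t(x_Q)\qquad\text{on }U_Q,\quad Q\in\cQ_j.\]
It is smooth, since it equals $K$ near $\Gamma_j$.

Let $Q\in\cQ_j$. We claim that
\begin{equation}\label{range}
\text{on $U_Q$, the values of $P^j_t$ and $P^{j+1}_t$ are within $4^{-j}$ of
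$I_Q(t)$.}
\end{equation}
A point of $U_Q$ at which $\chi_j>0$ is within $4^{-j}/\Lambda$ of $\Gamma_j$,
and hence of $\partial U_Q\subset Y_Q$. As $x_Q\in Y_Q$, the claim for $P^j$
follows by convexity. The same argument applies to $P^{j+1}$ on the cell of each
child of $Q$. The remaining points of $U_Q$ lie on the boundaries of the
children, so they belong to $Y_Q\cap\Gamma_{j+1}$, where $P^{j+1}=K$. This
proves \eqref{range}.

\emph{Step 2: the Hofer cost of each part.}
Let $\phi_j^t$ be the flow of $R^j=K-P^j$, and $\phi_j=\phi_j^1$. Since $R^j$
vanishes near $\Gamma_j$, this flow fixes $\Gamma_j$ and preserves every cell of
level $j$. The map $\psi_j=\phi_{j+1}^{-1}\phi_j$ is generated by
\[(R^j_t-R^{j+1}_t)\circ\phi^t_{j+1}=(P^{j+1}_t-P^j_t)\circ\phi^t_{j+1}.\]
Both $R^j$ and $R^{j+1}$ vanish near $\Gamma_j$. Thus $\phi^t_{j+1}$ also
preserves the cells of level $j$, and the displayed Hamiltonian is a sum of
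Hamiltonians with compact supports in these cells. By \eqref{range} it is
bounded on $U_Q$ by $w_Q(t)+2\cdot4^{-j}$. Proposition \ref{spread} yields
\begin{equation}\label{level}
\|\psi_j\|_\Hof\le C4^{-j}+C2^{-2nj}\sum_{Q\in\cQ_j}\int_0^1w_Q(t)\,dt.
\end{equation}
Moreover $|R^j|\le C\Lambda2^{-j}$, so $\|\phi_j\|_\Hof\to0$ as $j\to\infty$. It
follows that $\|\phi_k\|_\Hof\le\sum_{j\ge k}\|\psi_j\|_\Hof$.

It remains to compare $\phi_K$ with $\phi_k$. By \eqref{hof} their distance is
at most $2\int_0^1\max|P^k_t|\,dt$. By \eqref{range}, and since $P^k=K$ on
$\Gamma_k$, each value of $P_t^k$ is within $4^{-k}$ of $I_Q(t)$ for some
$Q\in\cQ_k$. If $Q''$ is a child of $Q'$, then $Y_{Q'}$ contains both $x_{Q'}$
and $x_{Q''}$. Passing through the ancestors of $Q$, we obtain
\begin{equation}\label{top}
\max|P^k_t|\le4^{-k}+\sum_{Q\in\cQ_{j_0}}|K_t(x_Q)|
+\sum_{j=j_0}^k\max_{Q\in\cQ_j}w_Q(t).
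\end{equation}
Since $\phi_K$ is conjugate to $\phi$, we conclude that for every $v\in V$,
\begin{equation}\label{total}
\|\phi\|_\Hof\le2\int_0^1\max|P^k_t|\,dt+\sum_{j\ge k}\|\psi_j\|_\Hof.
\end{equation}
The constants in \eqref{level}--\eqref{total} do not depend on $v$ or $\Lambda$.

\emph{Step 3: averaging.}
The set $\Gamma$ is a finite union of smoothly embedded closed cubes of
dimension $2n-1$. Hence for $Q\in\cQ_j$ the set $Y_Q$ satisfies the covering
condition in Lemma \ref{trace}(i) with $\rho=2^{-j}$, with exponent $2n-1$, and
with $A$ independent of $Q$ and $j$. If $n=1$, the length of $Y_Q$ is at most
$C2^{-j}$. In this case $Y_Q$ is also connected by rectifiable arcs. Indeed, the
union of the boundaries of the children is a connected graph, and from a point
of $\partial B_b\cap Q$ one can follow $\partial B_b$ until it meets
$\partial Q$, by the choice of $j_0$. So under either hypothesis of the theorem,
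\[\big(\E\,w_Q(t)^p\big)^{1/p}\le C2^{-js}[H_t]_{s,p},\qquad Q\in\cQ_j.\]
Since $\cQ_j$ has $m2^{2nj}$ elements, this implies
\[\E\ 2^{-2nj}\sum_{Q\in\cQ_j}w_Q(t)\le C2^{-js}[H_t]_{s,p},\qquad
\E\max_{Q\in\cQ_j}w_Q(t)\le C2^{j\beta}[H_t]_{s,p}.\]
Also $\E|K_t(x_Q)|\le C\|H_t\|_{L^1}\le C[H_t]_{s,p}$ by \eqref{density}.
Substitute \eqref{level} and \eqref{top} into \eqref{total} and average over
$v$. As $s>0$ and $\beta>0$, we get
\[\|\phi\|_\Hof\le C4^{-k}
+Cl\Big(1+\sum_{j=j_0}^k2^{j\beta}+\sum_{j\ge k}2^{-js}\Big)
\le C\big(4^{-k}+2^{k\beta}l\big),\]
which is \eqref{scale}.

If $l\ge2^{-j_0(2+\beta)}$, the choice $k=j_0$ gives $\|\phi\|_\Hof\le Cl$.
Otherwise choose $k\ge j_0$ with $2^{-(k+1)(2+\beta)}\le l<2^{-k(2+\beta)}$,
which gives $\|\phi\|_\Hof\le Cl^\alpha$. Taking the infimum over $H$ proves the
inequality.

\emph{Step 4: optimality.}
Fix $F\in C_c^\infty(\R^{2n})$ whose time-one map displaces a ball. For small
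$r>0$ transplant $F_r(z)=r^2F(z/r)$ to $M$ by a Darboux chart. By scaling,
$[F_r]_{s,p}\le Cr^{2+\beta}$. On the other hand, $\phi_{F_r}$ displaces a ball
of radius proportional to $r$, so $\|\phi_{F_r}\|_\Hof\ge cr^2$. Letting $r\to0$
rules out every exponent larger than $2/(2+\beta)$.
\end{proof}

\begin{proof}[Proof of non-degeneracy in Theorem \ref{T2}]
For $s=1$ it suffices to note that
$\int_M\dist(x,\phi_Hx)\,d\mu\le Cl_{1,p}(H)$. Let $sp>n$ and $\phi\ne1$. Choose
an open set $B$ displaced by $\phi$ and a Lagrangian torus $L\subset B$. Take
$V$ so small that $g_v(L)\subset B$ for all $v\in V$.

We recall why every Hamiltonian $K$ such that $\phi_K$ displaces $L$ satisfies
\begin{equation}\label{chek}
\int_0^1\osc_LK_t\,dt\ge e(L)
\end{equation}
(cf.\ \cite{Us}). Let $x_0\in L$ and $\eps>0$. Put
$P_t=\chi K_t+(1-\chi)K_t(x_0)$, where $0\le\chi\le1$ equals $1$ near $L$ and is
supported so close to $L$ that $\osc_MP_t\le\osc_LK_t+\eps$ for all $t$. The map
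$\phi_{K-P}$ fixes $L$ pointwise, so $\phi_K\phi_{K-P}^{-1}$ displaces $L$. By
\eqref{hof} its Hofer norm is at most $\int_0^1\osc_LK_t\,dt+\eps$. This proves
\eqref{chek}.

If $\phi_H=\phi$, then \eqref{chek} applies to $K=H\circ g_v$ for all $v\in V$.
Averaging and using Lemma \ref{trace}(i) with $Y=L$ and $k=n$, we get
$e(L)\le Cl_{s,p}(H)$, where $C$ does not depend on $H$. Thus
$\|\phi\|_{s,p}>0$.
\end{proof}

\section{Quasimorphisms and bi-Lipschitz embeddings}\label{S3}

Let $M$ be as in Theorem \ref{T3}, and let $L$ be the Clifford torus in
$\C P^n$, respectively the product of the equators in $S^2\times S^2$. Entov and
Polterovich \cite{EP03} constructed a homogeneous quasimorphism
$\nu:\Ham(M)\to\R$. Like every homogeneous quasimorphism, it is
conjugation-invariant and satisfies $\nu(\phi^{-1})=-\nu(\phi)$. After
multiplication by a non-zero constant it has the following properties.
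\begin{enumerate}
\item[(a)] For normalized Hamiltonians $H$ and $G$,
\[\nu(\phi_H)-\nu(\phi_G)\le\int_0^1\max_M(H_t-G_t)\,dt.\]
\item[(b)] If $F$ is normalized, autonomous and constant on $L$, then
$\nu(\phi_F)=F|_L$.
\end{enumerate}
Property (a) is the stability of spectral quasimorphisms (see \cite{En}).
Property (b) holds because $L$ is superheavy \cite{BEP,EP09}.

\begin{proof}[Proof of Theorem \ref{T3}]
We first derive from (a) and (b) the known Lagrangian control inequality (cf.\
\cite{LZ}): for normalized $H$,
\begin{equation}\label{control}
|\nu(\phi_H)|\le\int_0^1\max_L|H_t|\,dt.
\end{equation}
Let $F_0\ge0$ be a smooth function whose zero set is $L$, and let $\eps>0$. By
compactness there is $\lambda>0$ such that
$H_t\le\max_LH_t+\eps+\lambda F_0$ on $M$ for all $t$. Let $a$ be the mean of
$\lambda F_0$, and put $G=\lambda F_0-a$. Then $\nu(\phi_G)=-a$ by (b), and (a)
gives
\[\nu(\phi_H)\le-a+\int_0^1\big(\max_LH_t+\eps+a\big)\,dt
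=\int_0^1\max_LH_t\,dt+\eps.\]
The same bound for $-H_{1-t}$, which generates $\phi_H^{-1}$, completes the
proof of \eqref{control}.

By conjugation invariance we may replace $H$ by $H\circ g_v$ on the right-hand
side of \eqref{control}. Fix $x_0\in L$ and average over $v$. By \eqref{density}
and Lemma \ref{trace} with $Y=L$,
\[|\nu(\phi_H)|\le\int_0^1\Big(\E|H_t(g_vx_0)|+\E\osc_L(H_t\circ g_v)\Big)dt
\le Cl_{s,p}(H).\]
Here we use case (i) of the lemma with $k=n$ if $sp>n$, and case (ii) if
$n=s=p=1$. This is the required estimate. Finally, let $F$ be a function of mean
zero equal to $1$ on $L$. By (b), $|t|=|\nu(\phi_F^t)|\le C\|\phi_F^t\|_{s,p}$
for all $t\in\R$, so the diameter is infinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Polterovich and Shelukhin \cite{PS23} constructed an infinite-dimensional linear
space of functions of the height on $S^2$, on which
$\|\phi_F\|_\Hof\ge c\max|F|$. Related flats were found independently in
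\cite{CGHS}. Let $W$ be a $k$-dimensional subspace. Functions of the height
Poisson commute, so $F\mapsto\phi_F$ is a homomorphism on $W$. By
\eqref{coarse}, for every positive integer $N$,
\[cN\max|F|\le\|\phi_F^N\|_\Hof\le C\big(1+N\|\phi_F\|_{s,p}\big).\]
Letting $N\to\infty$ gives $\|\phi_F\|_{s,p}\ge c\max|F|$. Conversely,
$\|\phi_F\|_{s,p}\le[F]_{s,p}\le C\max|F|$ because $W$ is finite-dimensional.
This proves the first statement.

An equator is an embedded circle bisecting the area, and the quotient distance
between equators $E,E'$ is the infimum of the norms of the maps taking $E$ to
$E'$. For Hofer's metric, both assertions of the second statement are proved in
the recent preprint \cite{PS26}. They pass to $d_{s,p}$ by \eqref{coarse}.
\end{proof}

We now check that the range of exponents in Theorem \ref{T3} is exact. If $s<1$
and $sp\le n$, the estimate fails by Theorem \ref{T2}. Let $s=1$, $n\ge2$ and
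$p\le n$. As $L$ has codimension $n$, the usual logarithmic cut-offs give
functions $F$ equal to $1$ on $L$ with $\|F\|_{L^p}+[F]_{1,p}$ arbitrarily
small. Then $\nu(\phi_F^t)/t$ is close to $1$ by (b), while
$\|\phi_F^t\|_{1,p}\le|t|\,[F]_{1,p}$. So the estimate fails here too. Since
$|\nu|\le\|\cdot\|_\Hof$ by (a), the same example shows that \eqref{coarse} is
false on these manifolds for such $p$.

\appendix

\section{The case of vanishing distance}\label{A}

Let $s<1$ and $sp\le n$. Following Eliashberg and Polterovich \cite{ElP} and
Bauer, Harms and Preston \cite{BHP}, we deduce vanishing from the displacement
of an open set at arbitrarily small cost. Those authors cut off a Hamiltonian
near a moving hypersurface. We first use a zigzag shear, which leaves only thin
neighborhoods of finitely many Lagrangian planes to be moved.

On Euclidean space, $\|\cdot\|_{W^{s,p}}$ denotes the sum of the $L^p$-norm and
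the seminorm $[\,\cdot\,]_{s,p}$, defined with the dimension of that space. We
recall the proof of a standard fact.

\begin{lma}\label{cap}
Let $Z\subset[-2,2]^n$ be finite. There are smooth functions $\chi$ on $\R^n$,
supported in $[-3,3]^n$ and equal to $1$ near $Z$, with $\|\chi\|_{W^{s,p}}$
arbitrarily small.
\end{lma}

\begin{proof}
It suffices to treat $Z=\{0\}$, with support in a prescribed neighborhood of
$0$. Take a smooth function $a$ supported in a small ball about $0$ and equal to
$1$ near $0$, and put $a_i(x)=a(2^ix)$. If $sp<n$, then
$\|a_i\|_{W^{s,p}}\le C2^{i(s-n/p)}\to0$.

If $sp=n$, then $p>1$, and we take $\chi=\frac1N\sum_{i=1}^Na_i$. Its $L^p$-norm
is $O(1/N)$. We have $\|a_i(\cdot+h)-a_i\|_{L^p}\le C2^{-is}\min(1,2^i|h|)$.
Splitting the integral over $h$ into dyadic shells gives
\[[\chi]_{s,p}^p\le\frac{C}{N^p}\sum_{k\in\Z}
\Big(\sum_{i=1}^N2^{(k-i)s}\min(1,2^{i-k})\Big)^p\le CN^{1-p}.\]
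The last step is Young's inequality, as the sequence $2^{rs}\min(1,2^{-r})$ is
summable over $r\in\Z$. Now let $N\to\infty$.
\end{proof}

\begin{prop}\label{displace}
There is a non-empty open set $U\subset M$ that is displaced by Hamiltonian
diffeomorphisms $h$ with $\|h\|_{s,p}$ arbitrarily small.
\end{prop}

\begin{proof}
Use coordinates $(x,y)\in\R^n\times\R^n$, with $\dot x=\partial_yH$ and
$\dot y=-\partial_xH$. Fix $b\in C_c^\infty((-4,4)^n)$ with $b(y)=3y_1$ on
$[-1,1]^n$. The Hamiltonian $b(y)$ has the flow
$\theta_t(x,y)=(x+t\nabla b(y),y)$. All Hamiltonians constructed below are
supported in a compact set depending only on $b$ and $n$. After rescaling
$\omega$ we may regard this set as lying in a Darboux chart of $M$. Their
seminorms on $M$ are then at most $C$ times their Euclidean $W^{s,p}$-norms. Put
$U=(-1,1)^{2n}$.

Let $0<\eps<1$ and $Z=\eps\Z^n\cap[-2,2]^n$. By Lemma \ref{cap} choose $\chi$
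with $\|\chi\|_{W^{s,p}}<\eps$. Then choose $0<\delta<\eps/2$ so that $\chi=1$
on the open set $O$ of points at $\ell^\infty$-distance less than $\delta$ from
$Z$.

Take the $2\eps$-periodic function equal to $5|\xi|$ on $[-\eps,\eps]$, and
mollify it at scale $\delta$. The result $z$ satisfies $|z|\le5\eps$ and
$|z'|\le5$, with $|z'|=5$ at distance at least $\delta$ from $\eps\Z$. Let $K$
be the product of $\sum_iz(x_i)$ with a fixed cut-off function equal to $1$ on
$[-7,7]^{2n}$. Since $|K|\le C\eps$ and $|dK|\le C$,
\[[K]_{s,p}^p\le C\int_{\R^{2n}}\frac{\min(\eps,|w|)^p}{|w|^{2n+sp}}\,dw
\le C\eps^{p(1-s)},\]
with $C$ independent of $\delta$. On $U$ the map $\phi_K$ preserves $x$ and
sends $y_i$ to $y_i-z'(x_i)$. Consequently,
\begin{equation}\label{alt}
\text{each $(x,y)\in\phi_K(U)$ has $|y|_\infty>4$ or $x\in O\cap(-1,1)^n$.}
\end{equation}

Next put $G_t=(\chi(x)b(y))\circ\theta_t^{-1}=\chi(x-t\nabla b(y))\,b(y)$. The
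maps $\theta_t$, $0\le t\le1$, are uniformly bi-Lipschitz. Also
$\|\chi(x)b(y)\|_{W^{s,p}}\le C\|\chi\|_{W^{s,p}}$. To see this, estimate the
increments in $x$ and in $y$ separately, and use
\[\int_{\R^n}(|w|^2+|w'|^2)^{-(2n+sp)/2}\,dw'=c\,|w|^{-n-sp}.\]
Hence $l_{s,p}(G)\le C\eps$.

The map $\phi_G$ fixes all points with $|y|_\infty>4$, and these lie outside
$U$. On the open set $\theta_t(O\times\R^n)$ we have $G_t=b(y)$, so
$\phi_G=\theta_1$ on $O\times\R^n$. If $x\in(-1,1)^n$, then
$\theta_1(x,y)\notin U$: either $|y|_\infty\ge1$, or the coordinate $x_1$ is
increased by $3$. By \eqref{alt}, $h=\phi_G\phi_K$ displaces $U$. Finally,
$\|h\|_{s,p}\le C\eps^{1-s}$.
\end{proof}

\begin{proof}[Proof of vanishing in Theorem \ref{T2}]
Choose non-commuting $f,g\in\Ham(M)$ supported in $U$, and write
$[f,g]=fgf^{-1}g^{-1}$. If $h$ displaces $U$, then $hg^{-1}h^{-1}$ commutes with
$f$, so $[f,g]=[f,[g,h]]$. Two applications of \eqref{conj} give
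\[\|[f,g]\|_{s,p}\le(1+C_f)(1+C_g)\|h\|_{s,p}.\]
By Proposition \ref{displace}, $\|[f,g]\|_{s,p}=0$. The elements of norm zero
form a subgroup, which is normal by \eqref{conj}, and we have just seen that it
is non-trivial. Since $\Ham(M)$ is simple by Banyaga's theorem \cite{Ba}, this
subgroup is the whole group.
\end{proof}

\end{document}
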